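\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Gr}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cay}{cay}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A Lipschitz Comparison Principle]
{A Lipschitz Comparison Principle \\ for Random Subspaces and Random Rotations}
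\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that a uniformly random subspace of $\R^n$, of any dimension, is exactly a Lipschitz function of a normalized Gaussian matrix. The Lipschitz constant is at most $\sqrt3+o(1)$. A corresponding result holds for a random rotation and for every compact symmetric space with positive Ricci curvature. It yields a dimension-free waist inequality in every codimension. There is also a converse: the group $\SO(n)$ maps onto, and is the image of, round spheres of dimension proportional to $n^2$, by measure-preserving maps with universal Lipschitz constants.
\end{abstract}

\maketitle

\section{Main Results}

Random subspaces are a basic tool in high-dimensional geometry, and Gaussian matrices are the usual substitute for them in calculations. This paper concerns the extent to which that substitution is legitimate for \emph{arbitrary} functions.

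We write $\M^{n\times k}$ for the real $n\times k$ matrices, $|\cdot|$ for the Euclidean or Frobenius norm, and $\norm{\cdot}$ for the spectral norm. The Stiefel manifold $\V_k^n=\{Q\in\M^{n\times k}:Q^*Q=\Id\}$ and the rotation group $\SO(n)$ carry the Frobenius distance. The Grassmannian $\Gr_k^n$ of $k$-dimensional subspaces carries the geodesic distance, which is the $\ell_2$ norm of the principal angles. Each space has its uniform probability measure. A Gaussian matrix is \emph{normalized} when its entries are independent $\mathrm N(0,n^{-1})$ variables.

Several comparisons with the Gaussian model are available. Gromov and V.~Milman~\cite{GM} established Gaussian concentration for real-valued Lipschitz functions; see also~\cite{Mec}. Tropp~\cite{Tro} proved that a uniform $Q\in\V_k^n$ and a normalized Gaussian $G\in\M^{n\times k}$ satisfy
\begin{equation}\label{eq:tropp}
\E f(Q)\le\Bigl(1+\frac{k}{2n}\Bigr)\E f(G)\quad\text{for every norm $f$,}
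\end{equation}
along with a version for convex functions. Small blocks of a random rotation, and small families of its linear functionals, are approximately Gaussian~\cite{Jia,CM}. Closest to our subject are the limit theorems for Lipschitz observables in Gromov's theory of pyramids. Shioya and Takatsu~\cite{ST} obtained a Gaussian limit for $\V_k^n$ when $k\le n^{1/3-\eps}$, and Cacciatori, Shioya, Ursino, and Yokota~\cite{CSUY} recently obtained one for the classical groups.

Each of these results is either asymptotic or confined to a particular class of functions. We seek a single exact representation. Say that a map between two metric probability spaces is an \emph{$L$-transport} when it is $L$-Lipschitz and pushes the first measure forward to the second. The familiar ways to produce a frame from a Gaussian matrix, Gram--Schmidt and the polar factorization, are not even continuous. No continuous construction can commute with rotations on the left, because these rotations fix the zero matrix. Once we abandon that symmetry, a dimension-free transport exists.

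\begin{thm}[Lipschitz Comparison Principle]\label{thm:main}
Let $n\ge3$ and $1\le k<n$.
\begin{enumerate}
\item[(a)] Let $G\in\M^{(n-k)\times k}$ be a normalized Gaussian matrix. There is a map $T:\M^{(n-k)\times k}\to\Gr_k^n$ such that $T(G)$ is uniformly distributed and
\[
\dist(T(A),T(B))\le\sqrt{\frac{3n}{n-2}}\;|A-B|\quad\text{for all $A,B$.}
\]
\item[(b)] Let $G\in\M^{n\times n}$ be a normalized Gaussian matrix. There is a map $T:\M^{n\times n}\to\SO(n)$ such that $T(G)$ is uniformly distributed and
\[
|T(A)-T(B)|\le\sqrt{\frac{12n}{n-2}}\;|A-B|\quad\text{for all $A,B$.}
\]
The first $k$ columns of $T$ give a transport onto $\V_k^n$ with the same constant.
\end{enumerate}
\end{thm}

Part (a) uses exactly as many Gaussian variables as the Grassmannian has dimensions. When $k=o(n)$, its constant is asymptotically within a factor $1.051$ of the best possible (Section~\ref{sec:constant}). Both parts are instances of a general fact. Let $\gamma_d$ be the standard Gaussian measure on $\R^d$.

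\begin{thm}[Symmetric Spaces]\label{thm:sym}
Let $M$ be a compact connected Riemannian symmetric space of dimension $d$ with $\Ric\ge\kappa>0$. There is a $\sqrt{3/\kappa}$-transport from $(\R^d,\gamma_d)$ to $M$, equipped with its geodesic distance and normalized volume.
\end{thm}

This is a Riemannian counterpart of Caffarelli's contraction theorem~\cite{Caf}. E.~Milman~\cite{Mil} asked for such counterparts under a Ricci lower bound, and his conjectures have been disproved by Aryan~\cite{Ary} and by Dudarov and Mikulincer~\cite{DM}. The positive results include two-spheres of curvature at least one~\cite{AHZ} and log-Lipschitz perturbations of a measure on a fixed manifold~\cite{FMS}. Theorem~\ref{thm:sym} covers every compact connected semisimple Lie group and every Grassmannian with $n\ge3$, with no dependence on dimension or rank. Its proof is short. We observe that the volume of a symmetric space is \emph{uniformly log-concave} in exponential coordinates.

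It is natural to ask how much the comparison gives away. A Gaussian measure cannot be a continuous image of a compact space, so a converse must use its compact relative, the sphere. Let $\Sph^m(r)$ denote the $m$-dimensional sphere of radius $r$, with its geodesic distance and uniform measure. For $r=\sqrt{m/n}$, its coordinates are on the same scale as the entries of a normalized Gaussian matrix.

\begin{thm}[Equivalence with a Sphere]\label{thm:sphere}
There are universal constants $c,C>0$ with the following properties.
\begin{enumerate}
\item[(a)] If $k\le n$ and $2\le m\le cnk$, there is a $C$-transport from $\V_k^n$ to $\Sph^m(\sqrt{m/n})$. For $k=n$, we may replace $\V_n^n$ by $\SO(n)$.
\item[(b)] If $n\ge3$ and $s\ge Cn^2$, there is a $C$-transport from $\Sph^s(\sqrt{s/n})$ to $\SO(n)$.
\end{enumerate}
\end{thm}

Thus, up to universal factors in the dimension and the Lipschitz constant, a random rotation and a random point on a sphere have the same Lipschitz images. The statement covers maps into any metric space and events of any probability. Both dimension ranges have the optimal order, since a Lipschitz map cannot increase Hausdorff dimension. Part (a) can be viewed as a nonlinear Dvoretzky theorem in which the quotient is exactly round. Our constants in Theorem~\ref{thm:sphere} are very large, and we do not know whether the sphere can be given exactly the dimension of the group.

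Section~\ref{sec:examples} collects some consequences. We prove Theorems~\ref{thm:main} and~\ref{thm:sym} in Section~\ref{sec:proof}, together with an extension to Gibbs measures. Section~\ref{sec:converse} contains the proof of Theorem~\ref{thm:sphere}. The symbols $c$ and $C$ denote positive universal constants that may change from line to line.

\section{Some Examples}\label{sec:examples}

\subsection{How close is the constant to optimal?}\label{sec:constant}
Suppose that $T$ is an $L$-transport from $\gamma_d$ to a compact $d$-dimensional manifold $M$. It sends the ball of radius $r$ about the origin into a ball of radius $Lr$. Compare the measures of the two balls, and let $r\to0$, to obtain
\begin{equation}\label{eq:volume}
\vol(M)\le(2\pi)^{d/2}L^d.
\end{equation}
The Grassmannian has $d=k(n-k)$ and $\vol(\Gr_k^n)=\prod_{j=1}^k\vol(\Sph^{n-j})/\vol(\Sph^{j-1})$, where the spheres have unit radius. Stirling's formula gives $\log\vol(\Sph^{j-1})=(j/2)\log(2\pi e/j)+O(1)$. For $k\le n/2$, it follows that
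\[
\log\vol(\Gr_k^n)=\frac d2\log\frac{2\pi e}{n}+O\Bigl(k^2\log\frac{en}{k}\Bigr).
\]
When $k=o(n)$, the best constant in Theorem~\ref{thm:main}(a) therefore lies between $\sqrt e-o(1)\approx1.649$ and $\sqrt3+o(1)\approx1.732$. In contrast with~\eqref{eq:tropp}, it does not tend to one.

\subsection{Continuous functions of a random subspace}
Gromov's waist theorem~\cite{Gro} states that every continuous map $\R^d\to\R^j$, with $j\le d$, has a fiber whose $r$-neighborhood has Gaussian measure at least $\Prob\{\chi_j^2\le r^2\}$ for all $r>0$. Klartag~\cite{Kla} transferred this theorem to the cube by a Lipschitz transport; see also~\cite{AHK}. The same device now applies to symmetric spaces.

\begin{cor}[Waist Inequality]
Let $X$ be uniformly distributed on a space $M$ as in Theorem~\ref{thm:sym}. For every continuous $f:M\to\R^j$ with $j\le d$, there is a point $y\in\R^j$ such that
\[
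\Prob\{\dist(X,f^{-1}(y))\le r\}\ge\Prob\{\chi_j^2\le\kappa r^2/3\}\quad\text{for all $r>0$.}
\]
\end{cor}

\begin{proof}
Apply Gromov's theorem to $f\circ T$, where $T$ is the $L$-transport with $L=\sqrt{3/\kappa}$. The map $T$ sends the $(r/L)$-neighborhood of $(f\circ T)^{-1}(y)$ into the $r$-neighborhood of $f^{-1}(y)$.
\end{proof}

For instance, take any $j\le k(n-k)$ continuous functions of a subspace. With probability at least $1/2$, a random subspace lies within distance $\sqrt{6j/(n-2)}$ of one fixed joint level set. This distance is negligible compared with the diameter of $\Gr_k^n$ whenever $j=o(k(n-k))$. Classical concentration of measure is the case $j=1$.

\subsection{Vector-valued functions}
Let $F$ be a smooth map from $M$ to a finite-dimensional vector space, and let $\Phi$ be a convex function on that space. The Maurey--Pisier inequality~\cite[Thm.~2.2]{Pis}, applied to $F\circ T$, gives
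\[
\E\Phi(F(X)-\E F(X))\le\E\Phi\bigl(\tfrac\pi2\,DF(T(g))\,DT(g)\,g'\bigr)
\]
for independent $g,g'\sim\gamma_d$. Given $g$, the vector $DT(g)g'$ is Gaussian with covariance at most $(3/\kappa)\Id$. By Jensen's inequality,
\[
\E\Phi(F(X)-\E F(X))\le\E\Phi\bigl(\tfrac\pi2\sqrt{3/\kappa}\;DF(X)\,\xi\bigr),
\]
where $\xi$ is a standard Gaussian tangent vector at $X$. When $F$ is the inclusion of $\SO(n)$ in $\M^{n\times n}$, another application of Jensen's inequality yields $\E\Phi(Q)\le\E\Phi(3\pi G)$. So the linear case recovers Tropp's convex comparison, with a larger constant.

\subsection{A small rotation from a large one}
Assume that $3\le\ell\le cn$. Compose the two parts of Theorem~\ref{thm:sphere}, with a dilation in between. We obtain a $C\sqrt{n/\ell}$-transport from $\SO(n)$ to $\SO(\ell)$. It is a stable replacement for the discontinuous operation of orthogonalizing a corner of the matrix.

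\section{Proof of the Lipschitz Comparison Principle}\label{sec:proof}

The argument combines two classical results. The first is from~\cite{Caf}.

\begin{prop}[Caffarelli]\label{prop:caf}
Let $e^{-W}$ be a probability density on an open convex subset of $\R^d$. If $W(x)-\beta|x|^2/2$ is convex for some $\beta>0$, there is a $\beta^{-1/2}$-transport from $\gamma_d$ to this density.
\end{prop}

To state the second, let $M$ be a compact, simply connected symmetric space with base point $o$ and Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The inner product on $\mathfrak p=T_oM$ extends to an invariant inner product on $\mathfrak g$. For $X\in\mathfrak p$, define
\[
A_X:\mathfrak p\to\mathfrak k,\qquad A_XY=[X,Y].
\]
The Jacobi operator $Y\mapsto R(Y,X)X$ equals $A_X^*A_X$, so $\tr(A_X^*A_X)=\Ric(X,X)$. Denote its eigenvalues by $s_1(X)^2,\dots,s_d(X)^2$.

\begin{prop}[Exponential Coordinates]\label{prop:exp}
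The differential of $\exp_o$ at $X$ has singular values $|\sin s_i(X)/s_i(X)|$. The map $\exp_o$ is a diffeomorphism from $D=\{X\in\mathfrak p:\norm{A_X}<\pi\}$ onto a subset of $M$ with full measure.
\end{prop}

The first assertion is~\cite[Ch.~IV, Thm.~4.1]{Hel}. It identifies $\partial D$ as the first conjugate locus. The second assertion is Crittenden's theorem~\cite{Cri} that the cut locus of a simply connected symmetric space coincides with its first conjugate locus.

\begin{lemma}[Log-Concavity of the Volume]\label{lem:logconcave}
The set $D$ is convex. The normalized volume of $M$ is the image under $\exp_o$ of a density $e^{-W}$ on $D$ for which $W(X)-\Ric(X,X)/6$ is convex.
\end{lemma}

\begin{proof}
The map $X\mapsto A_X$ is linear, so $D$ is convex. By Proposition~\ref{prop:exp}, the density is proportional to $\prod_i\sin s_i(X)/s_i(X)$. Euler's product for the sine gives
\[
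-\log\frac{\sin s}{s}=\sum_{j\ge1}\frac{\zeta(2j)}{j\pi^{2j}}\,s^{2j}\quad\text{for $|s|<\pi$.}
\]
All coefficients are positive, and the first one is $1/6$. Sum over $i$ to reach
\[
W(X)=\mathrm{const}+\frac16\Ric(X,X)+\sum_{j\ge2}\frac{\zeta(2j)}{j\pi^{2j}}\norm{A_X}_{S_{2j}}^{2j},
\]
where $\norm{\cdot}_{S_p}$ is the Schatten $p$-norm. Each term of the series is a convex function of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
The universal cover of $M$ is a symmetric space with the same Ricci bound. It is compact by Myers's theorem, and the covering map is a $1$-transport. We may therefore assume that $M$ is simply connected. Lemma~\ref{lem:logconcave} and Proposition~\ref{prop:caf}, with $\beta=\kappa/3$, supply a $\sqrt{3/\kappa}$-transport from $\gamma_d$ to $e^{-W}$. Compose it with $\exp_o$, which is $1$-Lipschitz on $\mathfrak p$ by Proposition~\ref{prop:exp}.
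\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Grassmannian is a symmetric space with $\Ric=n-2$. The group $\SO(n)$, with the metric induced by the Frobenius inner product, is a symmetric space with $\Ric=(n-2)/4$. Apply Theorem~\ref{thm:sym} to the entries of $\sqrt n\,G$. In part (b), use only the entries above the diagonal, and note that the geodesic distance dominates the Frobenius distance.
\end{proof}

On a group, the log-concavity survives when we add a potential.

\begin{thm}[Gibbs Measures]\label{thm:gibbs}
Let $M$ be a compact connected Lie group with a bi-invariant metric and $\Ric\ge\kappa>0$. Assume that $V\in C^2(M)$ satisfies $\nabla^2V\succeq-\theta\Id$, where $0\le(1+\pi)\theta<\kappa/3$. There is a $(\kappa/3-(1+\pi)\theta)^{-1/2}$-transport from $\gamma_{\dim M}$ to the probability measure proportional to $e^{-V}\,\mathrm{d}\vol$.
\end{thm}

\begin{proof}
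Pass to the universal cover. By the preceding argument, it suffices to show that $V\circ\exp$ has Hessian at least $-(1+\pi)\theta\Id$.

Let $Z$ be the gradient of $V$ at a point $g$, left-translated to the Lie algebra. We claim that $\norm{\ad_Z}\le2\pi\theta$. A maximal abelian subalgebra that contains $Z$ has a real root $\alpha$ with $\norm{\ad_Z}=\langle\alpha,Z\rangle$. The function $h(t)=V(g\exp(t\alpha))$ has period $P=4\pi/|\alpha|^2$, and $h''\ge-\theta|\alpha|^2$. Hence $0=h(P)-h(0)\ge P\langle\alpha,Z\rangle-\theta|\alpha|^2P^2/2$, which is the claim.

Now consider the curve $g(t)=\exp(X+tY)$ with velocity $\xi=g^{-1}g'$. Set $Y_r=e^{-r\ad_X}Y$, so that $|Y_r|=|Y|$. Duhamel's formula gives
\[
\xi(0)=\int_0^1Y_r\,\mathrm dr\quad\text{and}\quad
\xi'(0)=-\int_0^1\!\!\int_0^r[Y_u,Y_r]\,\mathrm du\,\mathrm dr.
\]
Therefore $(V\circ g)''(0)=\nabla^2V(\xi,\xi)+\langle Z,\xi'\rangle\ge-\theta|Y|^2-\frac12\norm{\ad_Z}|Y|^2\ge-(1+\pi)\theta|Y|^2$.
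\end{proof}

Taking $M=\SO(n)^J$, we obtain a Gaussian representation for a system of weakly interacting rotations, with a constant that does not depend on $J$.

\section{The Converse}\label{sec:converse}

Caffarelli's argument requires a bounded Hessian for the potential of the source, which is impossible when the source has compact support. We first show that the Hessian may blow up, provided that the gradient controls the blowup. Then we verify this condition for a marginal of a random frame.

\subsection{Transport from a compactly supported measure}
Fix $K=54$. In dimension $m$, put $N=4K^2m$. Call a probability density $e^{-U}$ on a bounded open convex subset of $\R^m$ an \emph{admissible source} when $U$ is $C^2$, tends to $+\infty$ at the boundary, and satisfies
\begin{equation}\label{eq:source}
\Id\preceq\nabla^2U\preceq K\bigl(1+|\nabla U|^2/N\bigr)\Id.
\end{equation}
For $a>0$, call a probability density $e^{-W}$ on the open unit ball of $\R^m$ an \emph{$a$-admissible target} when $W$ is $C^2$ and
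\begin{equation}\label{eq:target}
\nabla^2W(y)\succeq\frac{am}{1-|y|}\,\Id\quad\text{and}\quad
e^{-W(y)}\ge\frac{(a(1-|y|))^m}{\omega_m}.
\end{equation}
Here $\omega_m$ is the volume of the unit ball.

\begin{lemma}[Transport with a Barrier]\label{lem:barrier}
From each admissible source to each $a$-admissible target, there is a $C_am^{-1/2}$-transport, defined on all of $\R^m$. The constant $C_a$ depends only on $a$.
\end{lemma}

The proof uses Brenier's theorem and Caffarelli's regularity theory in the following form~\cite[Sec.~1]{ADM}.

\begin{prop}[The Brenier Map]\label{prop:brenier}
Let $e^{-U}$ be a probability density on $\R^m$, and let $e^{-W}$ be a probability density on an open ball. Assume that $U$ and $W$ are $C^1$ and that $W$ is bounded. There is a convex $\varphi\in C^2(\R^m)$ whose gradient takes values in the ball, pushes $e^{-U}$ forward to $e^{-W}$, and satisfies
\[
\log\det\nabla^2\varphi=W(\nabla\varphi)-U.
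\]
\end{prop}

The idea is that points where $\nabla^2U$ is large must be sent near the boundary of the ball, where $\nabla^2W$ is also large. Step 3 below locates the image of a point by monotonicity and a comparison of masses, as in~\cite{CF}. Step 4 follows Caffarelli's second-difference argument~\cite{Caf}.

\begin{proof}[Proof of Lemma~\ref{lem:barrier}]
\emph{Step 1: Regularization.} For $0<\eps\le1/2$, define $U_\eps(x)=\min_z\{U(z)+|x-z|^2/2\eps\}$. The minimizer is determined by $x=z+\eps\nabla U(z)$, and
\[
\nabla U_\eps(x)=\nabla U(z),\qquad\nabla^2U_\eps(x)=\nabla^2U(z)\bigl(\Id+\eps\nabla^2U(z)\bigr)^{-1}.
\]
Replace the source with the density proportional to $e^{-U_\eps}$, and condition the target on the ball of radius $R=1-\eps$. As $\eps\to0$, both measures converge in total variation to the original ones. By the Arzel\`a--Ascoli theorem, it is enough to prove the Lipschitz bound for the modified pair, uniformly in $\eps$.

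We keep the names $U$ and $W$. The bounds~\eqref{eq:target} remain valid for $|y|<R$. On all of $\R^m$, we now have
\begin{equation}\label{eq:reg}
\tfrac12\Id\preceq\nabla^2U\preceq\min\{K\Lambda,\eps^{-1}\}\,\Id
\quad\text{where}\quad\Lambda:=1+|\nabla U|^2/N.
\end{equation}
Let $T=\nabla\varphi$ be the map from Proposition~\ref{prop:brenier}.

\emph{Step 2: The density is small where $\Lambda$ is large.} Wherever $|\nabla U|\le\sqrt N=2K\sqrt m$, we have $\nabla^2U\preceq2K\Id$. Following rays from the minimizer of $U$, we see that both bounds hold on the ball of radius $\sqrt m$ about that point. On this ball, $U\le\min U+Km$. Since the ball has volume at least one, $e^{-\min U}\le e^{Km}$.

Along the flow $\dot x=-\nabla U(x)$, which converges to the minimizer,
\[
\frac{\mathrm d}{\mathrm dt}\log\Lambda
=-\frac{2\nabla^2U(\nabla U,\nabla U)}{N\Lambda}
\ge-\frac{2K}{N}|\nabla U|^2=\frac{2K}{N}\frac{\mathrm dU}{\mathrm dt}.
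\]
Integration yields $U-\min U\ge2Km\log\Lambda$. Therefore,
\begin{equation}\label{eq:small}
e^{-U}\le e^{Km}\Lambda^{-2Km}.
\end{equation}

\emph{Step 3: Such points are sent near the boundary.} We claim that
\begin{equation}\label{eq:near}
1-|T(x)|\le\eps+C_a/\Lambda(x).
\end{equation}
Put $y=T(x)$, $\delta=R-|y|$, and $\alpha=\Lambda(x)^{-1/2}$. Choose a unit vector $v$ with $\nabla U(x)=|\nabla U(x)|v$. Let $\mathcal B$ be the ball with center $y+\delta v/4$ and radius $\alpha\delta/4$. Its points have norm at most $R-\delta/2$, so its target measure is at least $(a\alpha\delta^2/8)^m$.

Suppose that $T(x')\in\mathcal B$. Monotonicity, $\langle x'-x,T(x')-y\rangle\ge0$, forces $\langle x'-x,v\rangle\ge-\alpha|x'-x|$. Since $\alpha|\nabla U(x)|\le\sqrt N$, the lower bound in~\eqref{eq:reg} gives
\[
U(x')\ge U(x)-\sqrt N|x'-x|+\tfrac14|x'-x|^2\ge U(x)-2N+\tfrac18|x'-x|^2.
\]
Integrate $e^{-U}$ over $T^{-1}(\mathcal B)$, and invoke~\eqref{eq:small}:
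\[
(a\alpha\delta^2/8)^m\le e^{-U(x)}e^{2N}(8\pi)^{m/2}\le C^m\Lambda(x)^{-2Km}.
\]
Thus $\delta^2\le C_a\Lambda(x)^{1/2-2K}\le C_a\Lambda(x)^{-2}$, which implies~\eqref{eq:near}.

\emph{Step 4: The maximum principle.} Fix a unit vector $u$ and $0<h\le\eps$. By convexity,
\begin{equation}\label{eq:psi}
0\le\psi(x):=\varphi(x+hu)+\varphi(x-hu)-2\varphi(x)\le h\langle T(x+hu)-T(x-hu),u\rangle.
\end{equation}
We first check that $\psi$ vanishes at infinity. Suppose that $|x_i|\to\infty$, that $x_i/|x_i|\to v$, and that $T(x_i)\to y$. Monotonicity gives $\langle y-y',v\rangle\ge0$ for every $y'$ in the range of $T$, which is dense in the ball of radius $R$. Hence $y=Rv$. It follows that $T(x)-Rx/|x|\to0$, so $\psi(x)\to0$ as $|x|\to\infty$.

Let $x$ maximize $\psi$, and put $y=T(x)$. The first-order condition says that $T(x\pm hu)=y\pm w$ for some vector $w$. The second-order condition says that $2\nabla^2\varphi(x)\succeq\nabla^2\varphi(x+hu)+\nabla^2\varphi(x-hu)$. Because $\log\det$ is increasing and concave, the equation in Proposition~\ref{prop:brenier} implies that
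\[
W(y+w)+W(y-w)-2W(y)\le U(x+hu)+U(x-hu)-2U(x).
\]
The left side equals $\int_{-1}^1(1-|t|)\nabla^2W(y+tw)(w,w)\,\mathrm dt$. On one half of this interval, $|y+tw|\ge|y|$. So the left side is at least $am|w|^2/(2(1-|y|))$.

On the segment from $x-hu$ to $x+hu$, the gradient of $U$ differs from $\nabla U(x)$ by at most $h/\eps\le1$, so $\Lambda\le2\Lambda(x)$ there. The right side is therefore at most $h^2\min\{2K\Lambda(x),\eps^{-1}\}$. In view of~\eqref{eq:near},
\[
am|w|^2\le2h^2\min\{2K\Lambda(x),\eps^{-1}\}\,\bigl(\eps+C_a/\Lambda(x)\bigr)\le2h^2(1+2KC_a).
\]
By~\eqref{eq:psi}, $\max\psi\le2h|w|\le C_a'h^2m^{-1/2}$. Let $h\to0$ to conclude that $\nabla^2\varphi\preceq C_a'm^{-1/2}\Id$.
\end{proof}

\subsection{From a frame to a sphere}
A corner of a random frame has a log-concave density~\cite[Ch.~7]{Eat}.

\begin{prop}[Density of a Corner]\label{prop:corner}
Assume that $q\le\min\{k,\ell\}$ and $\ell+q\le n$. The upper-left $\ell\times q$ block of a uniform $Q\in\V_k^n$ has density proportional to $\det(\Id-Z^*Z)^p$ on $\{\norm Z<1\}$, where $p=(n-\ell-q-1)/2$.
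\end{prop}

A single large singular value makes the Hessian of this potential too large for~\eqref{eq:source}. We remove the effect by projecting onto a well-chosen subspace. The choice comes from V.~Milman's form of Dvoretzky's theorem~\cite{FLM}: if a norm on $\R^D$ has mean $\mu$ and maximum $b$ on the unit sphere, then for each $m\le cD\mu^2/b^2$ there is an $m$-dimensional subspace on which the norm is at least $(\mu/2)|\cdot|$.

\begin{lemma}[Flat Lifts]\label{lem:lift}
Let $q\le\ell$ and $m\le c\ell q$. There is an $m$-dimensional subspace $E\subset\M^{\ell\times q}$ with the following property. Each $v\in E$ is the orthogonal projection of a matrix $A$ with $\norm A\le3|v|/\sqrt q$.
\end{lemma}

\begin{proof}
The trace norm has maximum $\sqrt q$ on the Frobenius unit sphere. Apply~\eqref{eq:tropp} on $\V_q^\ell$ to see that a standard Gaussian matrix $\Gamma\in\M^{\ell\times q}$ satisfies $\E\norm\Gamma_{S_1}\ge\frac23q\sqrt\ell$. Since $\E|\Gamma|\le\sqrt{\ell q}$, the spherical mean is at least $\frac23\sqrt q$. We obtain a subspace $E$ on which $|X|\le3q^{-1/2}\norm X_{S_1}$. Extend the functional $\langle v,\cdot\rangle$ from $E$ by the Hahn--Banach theorem, and recall that the spectral norm is dual to the trace norm.
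\end{proof}

\begin{lemma}[An Admissible Marginal]\label{lem:marginal}
If $1\le m\le cnk$, there is a linear map $\M^{n\times k}\to\R^m$ of norm at most $\sqrt n$ that pushes the uniform measure on $\V_k^n$ forward to an admissible source.
\end{lemma}

\begin{proof}
If $c$ is small, the hypothesis forces $n\ge200$. Take $\ell=\lfloor n/100\rfloor$ and $q=\min\{k,\ell\}$. Then $\ell\ge n/200$, $q\ge k/200$, and $6\ell\le p\le n/2$. For small $c$, Lemma~\ref{lem:lift} applies, and $pq\ge N=4K^2m$.

Let $f=e^{-V}$ be the density from Proposition~\ref{prop:corner}. Since $p>2$, its extension by zero is $C^2$. Write $B=(\Id-Z^*Z)^{-1}\succeq\Id$ and $\tau=\tr B^2$. For a direction $A$, set $H=Z^*A+A^*Z$. Differentiation gives
\[
\nabla V=2pZB\quad\text{and}\quad\nabla^2V(A,A)=2p\tr(BA^*A)+p\tr(BHBH).
\]
Because $\norm H\le2\norm A$,
\begin{equation}\label{eq:hessV}
2p|A|^2\le\nabla^2V(A,A)\le6p\tau\norm A^2.
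\end{equation}
We also have $\tr(BHBH)\le4|B^{1/2}Z^*AB^{1/2}|^2$. Summing over the standard basis of $\M^{\ell\times q}$, we find that
\[
\Delta V\le2p\ell\tr B+4p(\tr B)^2\le6p\ell\tau\le p^2\tau.
\]
On the other hand, $|\nabla V|^2=4p^2\tr(B^2-B)\ge2p^2(\tau-q)$. Together,
\begin{equation}\label{eq:lap}
\Delta f=(|\nabla V|^2-\Delta V)f\ge p^2(\tau-2q)f.
\end{equation}

Let $P_E$ be the orthogonal projector onto the subspace from Lemma~\ref{lem:lift}. The density of $P_EZ$ is $\rho(y)=\int_{E^\perp}f(y+z)\,\mathrm dz$. It is $C^2$ on $E$, and it is positive precisely on a bounded open convex set. By Pr\'ekopa's theorem~\cite{Pre} and~\eqref{eq:hessV}, we have $-\nabla^2\log\rho\succeq2p\Id$ on that set.

Let $\E_y$ denote expectation given $P_EZ=y$. Derivatives along $E^\perp$ integrate to zero, so~\eqref{eq:lap} and the log-concavity of $\rho$ imply that
\[
p^2(\E_y\tau-2q)\le\frac{\Delta\rho}{\rho}=|\nabla\log\rho|^2+\Delta\log\rho\le|\nabla\log\rho|^2.
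\]
For a unit vector $v\in E$, choose a flat lift $A$. Then $\rho(y+tv)=\int_{E^\perp}f(y+z+tA)\,\mathrm dz$, and hence
\[
-\partial_v^2\log\rho=\E_y\nabla^2V(A,A)-\Var_y(\partial_AV)
\le\frac{54p}{q}\E_y\tau\le108p+\frac{54}{pq}|\nabla\log\rho|^2.
\]
After rescaling, the potential $U$ of $\sqrt{2p}\,P_EZ$ satisfies $\Id\preceq\nabla^2U\preceq54(1+|\nabla U|^2/(pq))\Id$. Since $pq\ge N$, this implies~\eqref{eq:source}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}(a)]
The map $y\mapsto\exp_o(\pi y)$ is a $\pi$-transport from the density
\[
e^{-W(y)}\propto\Bigl(\frac{\sin\pi|y|}{\pi|y|}\Bigr)^{m-1}=\prod_{j\ge1}\Bigl(1-\frac{|y|^2}{j^2}\Bigr)^{m-1},\qquad|y|<1,
\]
to the unit sphere $\Sph^m$. Each factor is log-concave, and the first one shows that $\nabla^2W\succeq(m-1)(1-|y|)^{-1}\Id$. Moreover, $1-r\le\sin(\pi r)/(\pi r)\le1$ on $[0,1]$. So this target is $\frac12$-admissible when $m\ge2$. Lemmas~\ref{lem:marginal} and~\ref{lem:barrier} now produce a $C\sqrt{n/m}$-transport from $\V_k^n$ to $\Sph^m$. Dilate by $\sqrt{m/n}$. The construction reads only the first $q<n$ columns, so it applies equally to $\SO(n)$.
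\end{proof}

\subsection{From a sphere to a rotation}
Lemma~\ref{lem:barrier} lets us turn a sphere into a truncated Gaussian measure. We feed that measure to the map from Theorem~\ref{thm:sym}, smooth the exponentially small error, and remove it by Moser's method~\cite{Mos}. Throughout this subsection, $\SO(n)$ has its geodesic distance, and densities on it refer to the Haar probability measure.

\begin{lemma}[Removing a Small Error]\label{lem:moser}
Let $n\ge3$. Suppose that $h$ is a $C^1$ probability density on $\SO(n)$ with $|h-1|\le1/2$ and $|\nabla h|\le1$. There is a $C$-transport from $h$ to the Haar measure.
\end{lemma}

\begin{proof}
Since $\Ric\ge1/4$, the heat semigroup obeys $\norm{\nabla P_tf}_\infty\le\frac12(e^{t/2}-1)^{-1/2}\norm f_\infty$; see~\cite[Thm.~4.7.2]{BGL}. This bound is integrable over $t>0$. The function $u=\int_0^\infty P_t(h-1)\,\mathrm dt$ solves $\Delta u=1-h$, and $|\nabla u|\le C$. A unit left-invariant vector field $X$ commutes with $P_t$, so the same bound, applied to $Xh$, shows that $u\in C^2$ and $|\nabla Xu|\le C$. As $\nabla^2u(X,X)=XXu$, we have $\norm{\nabla^2u}\le C$.

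Set $h_t=(1-t)h+t$ and $v_t=-\nabla u/h_t$ for $0\le t\le1$. Then $\partial_th_t+\operatorname{div}(h_tv_t)=0$ and $\norm{\nabla v_t}\le C$. The time-one flow of $v_t$ is an $e^C$-transport from $h$ to the Haar measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}(b)]
Put $d=n(n-1)/2$ and $m=2d$. Let $\lambda\ge1$ be a universal constant, to be selected in Step 3.

\emph{Step 1: The source.} The hypothesis on $s$ ensures that $N':=(s-m-1)/2\ge N$. Dilate the sphere to radius $\sqrt{2N'}$, and keep the first $m$ coordinates. This map is $\sqrt n$-Lipschitz. The image has potential $U=-N'\log(1-t)+\mathrm{const}$, where $t=|x|^2/(2N')$. We compute
\[
\nabla U=\frac{x}{1-t},\qquad\nabla^2U=\frac{\Id}{1-t}+\frac{\nabla U\otimes\nabla U}{N'},\qquad
\frac1{1-t}\le1+\frac{|\nabla U|^2}{2N'}.
\]
Hence the image is an admissible source.

\emph{Step 2: The target.} Define $\chi(r)=1-(2r-1)_+^3$ on $[0,1]$, and put $b=-\log\chi$. The function $b$ is convex and increasing, and $1-r\le\chi(r)\le1$. For $3/4\le r<1$, we have $b'\ge1/(4(1-r))\ge1$ and $b''\ge(b')^2\ge b'$. For $r\le3/4$, we have $\lambda\ge1/(4(1-r))$. It follows that the density proportional to $e^{-\lambda m|y|^2/2}\chi(|y|)^m$ is $a$-admissible with $a=\min\{1/4,e^{-\lambda/2}\}$.

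Apply Lemma~\ref{lem:barrier}, and dilate by $\sqrt{\lambda m}$. We obtain a $C_\lambda\sqrt n$-transport from the sphere to the probability measure proportional to $\eta\,\gamma_m$, where
\[
\eta(z)=\chi\bigl(|z|/\sqrt{\lambda m}\bigr)^m\quad\text{for $|z|\le\sqrt{\lambda m}$}
\]
and $\eta=0$ elsewhere. The function $\eta$ is $C^1$, it equals one for $|z|^2\le\lambda d/2$, and $|\nabla\eta|\le6\sqrt m$.

\emph{Step 3: Smoothing.} Write $z=(x,A)$, where $x\in\R^d$ and $A$ is an antisymmetric $n\times n$ matrix with the Frobenius norm. Theorem~\ref{thm:sym} provides a $(6/\sqrt n)$-transport $T$ from $\gamma_d$ to $\SO(n)$. With $S=A/(2\sqrt n)$, define
\[
\cay(A)=(\Id+S)(\Id-S)^{-1}\quad\text{and}\quad\Psi(x,A)=T(x)\cay(A).
\]
The Cayley transform is a diffeomorphism onto the rotations that do not have the eigenvalue $-1$. Its differential is $Y\mapsto n^{-1/2}(\Id-S)^{-1}Y(\Id-S)^{-1}$. This differential has norm at most $n^{-1/2}$, its inverse has norm at most $\sqrt n(1+|A|^2)$, and its Jacobian is $n^{-d/2}\det(\Id+S^*S)^{-(n-1)/2}$. In particular, $\Psi$ is $(7/\sqrt n)$-Lipschitz. By right invariance, $\Psi$ pushes $\gamma_m$ forward to the Haar measure.

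The image of $\gamma_d$ under the Cayley transform has the following density at the point $\cay(A)$:
\[
J(A)=(2\pi)^{-d/2}n^{d/2}\vol(\SO(n))\,e^{-|A|^2/2}\det(\Id+S^*S)^{(n-1)/2}.
\]
Use~\eqref{eq:volume} and $\det(\Id+S^*S)\le e^{|S|^2}$ to see that $J(A)\le6^de^{-3|A|^2/8}$. Direct differentiation gives $|\nabla\log J|\le2|A|$.

For each $x$, define $\beta_x(\cay(A))=(1-\eta(x,A))J(A)$. The preceding estimates show that, at $\cay(A)$,
\[
|\beta_x|+|\nabla\beta_x|\le C_0^d\,e^{-|A|^2/4}\,\mathbf 1\{|x|^2+|A|^2\ge\lambda d/2\}\le C_0^d\,e^{-\lambda d/8}e^{|x|^2/4}.
\]
The gradient is taken on the group, and the universal constant $C_0$ does not depend on $\lambda$. The first bound tends to zero as $|A|\to\infty$, so $\beta_x$ extends by zero to a $C^1$ function on $\SO(n)$.

The image of $(1-\eta)\gamma_m$ under $\Psi$ has density $\beta(g)=\int\beta_x(T(x)^{-1}g)\,\mathrm d\gamma_d(x)$. Left translations are isometries, and $\int e^{|x|^2/4}\,\mathrm d\gamma_d=2^{d/2}$. Therefore $\beta$ is $C^1$, and
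\[
|\beta|+|\nabla\beta|\le\bigl(\sqrt2\,C_0e^{-\lambda/8}\bigr)^d\le1/10
\]
once we fix $\lambda$ large enough.

\emph{Step 4: Correction.} The map $\Psi$ pushes the normalized measure $\eta\,\gamma_m$ forward to the density $h=(1-\beta)/(1-\int\beta)$, which meets the requirements of Lemma~\ref{lem:moser}. Composing the maps, we arrive at a transport from $\Sph^s(\sqrt{s/n})$ to $\SO(n)$ with constant $C_\lambda\sqrt n\cdot(7/\sqrt n)\cdot C$. This constant is universal.
\end{proof}

\end{document}
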